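\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{mathtools,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\title[Isospectral four-manifolds]{Finiteness and compactness for four-dimensional isospectral manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that closed four-manifolds with a given Laplace spectrum belong to finitely many diffeomorphism types, with no further hypothesis. Their smooth compactness can fail only through the formation of an orbifold point with nontrivial group. In particular, it holds in every conformal class. The starting point is a lower bound for the heat trace, valid in all dimensions, which prevents collapse in dimensions three and four. It also gives a uniform version of the three-dimensional theorem of Li, Wu and Zhou.
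\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian $n$-manifold, and let $\Delta=-\operatorname{div}\nabla$ act on functions. The eigenvalues of $\Delta$ determine neither the metric nor the topology \cite{Mil,Sun}. One expects instead that the manifolds sharing a spectrum form a $C^\infty$ compact set modulo diffeomorphisms, and so have finitely many diffeomorphism types.

For surfaces this is due to Osgood, Phillips and Sarnak \cite{OPS}. In dimension three, Chang and Yang proved it within a conformal class \cite{CY}, and Anderson proved it assuming a lower bound for the length $\ell(g)$ of the shortest closed geodesic \cite{And}. Results in general dimension assume control of Sobolev constants or of curvature \cite{BPP,Zho}. Li, Wu and Zhou recently removed Anderson's hypothesis by locating a singularity of the wave trace.

\begin{theorem}[Li--Wu--Zhou \cite{LWZ}]\label{thm:LWZ}
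On an isospectral class of closed three-manifolds, $\ell(g)$ has a positive lower bound. The class is $C^\infty$ compact modulo diffeomorphisms and has finitely many diffeomorphism types.
\end{theorem}

In dimension four the coefficient $a_2$ of the heat trace still bounds $\int|\Rm|^2$, but this quantity is now scale invariant. The compactness theorems of Liu and Wang \cite{LW} and of Xu \cite{Xu} fix a conformal class and impose a smallness condition as well. We know of no earlier unconditional result.

For a finite group $\Gamma\subset O(4)$ acting freely on $S^3$, let $C_\Gamma=(\R^4\setminus\{0\})/\Gamma$ with its flat metric. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\mathcal I$ be the class of all closed connected four-manifolds with a given spectrum.
\begin{enumerate}
\item[(i)] There are $v,d_0>0$ such that every member of $\mathcal I$ satisfies $\diam M\le d_0$ and $\Vol B(x,s)\ge vs^4$ for all $x$ and all $s\le1$.
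\item[(ii)] $\mathcal I$ contains finitely many diffeomorphism types.
\item[(iii)] Every sequence $(M_j,g_j)$ in $\mathcal I$ has a subsequence which either converges smoothly modulo diffeomorphisms, or forms an orbifold point in the following sense. There are $\Gamma\ne\{1\}$, scales $\rho_j\to0$, and embeddings $F_j$ into $M_j$ of annuli exhausting $C_\Gamma$, such that $\rho_j^{-2}F_j^*g_j$ and its inverse converge to those of $C_\Gamma$ in $L^p_{\rm loc}$ for every $p<\infty$, with curvature tending to zero in $L^2_{\rm loc}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:conformal}
Every sequence of isospectral metrics in one conformal class on a closed four-manifold has a subsequence converging smoothly modulo diffeomorphisms. So does every isospectral sequence of four-manifolds whose Yamabe constants exceed a fixed number greater than $Y(S^4)/\sqrt2$.
\end{corollary}

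We do not know whether the second alternative in (iii) ever occurs, so unconditional smooth compactness in dimension four is not proved here. The difficulty is that the vertex of $\R^4/\Gamma$ adds a positive constant to the heat trace. This constant could compensate for the curvature lost in a bubble.

Parts (i) and (ii) need much less than the full spectrum. Write
\[
 \Tr e^{-t\Delta}\sim(4\pi t)^{-n/2}\sum_{m\ge0}a_mt^m,
\]
and let $\mathcal M_n(A)$ be the class of closed connected $n$-manifolds with
\begin{equation}\label{eq:class}
 A^{-1}\le a_0\le A,\qquad (4\pi t)^{n/2}\Tr e^{-t\Delta}\le a_0+a_1t+At^2\quad(0<t\le1).
\end{equation}
Each isospectral class lies in some $\mathcal M_n(A)$. We prove (i) and (ii) for all of $\mathcal M_4(A)$, and we obtain a uniform form of Theorem~\ref{thm:LWZ}.

\begin{theorem}\label{thm:three}
If $(M,g)\in\mathcal M_3(A)$ and $|a_3|+|a_4|\le A$, then $|\Rm|$, $\diam M$, $\inj(g)^{-1}$ and $\ell(g)^{-1}$ are bounded in terms of $A$ alone.
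\end{theorem}

The proof of Theorem~\ref{thm:main} has three steps. First, we average Ni's entropy formula \cite{Ni} over the pole of the heat kernel and compare the result with the heat trace. Collapse at scale $s$ is then confined to a set of volume $O(s^4)$, which gives (i). The Fisher information of the heat kernel has recently been used for volume growth under $\Ric\ge0$; see \cite{Ge}. Here no pointwise curvature bound is available.

Second, we prove a finiteness theorem which does not involve the spectrum.

\begin{theorem}\label{thm:finite}
For all $A,v>0$, the closed connected four-manifolds with
\[
 \diam M\le1,\qquad\int_M|\Rm|^2\le A,\qquad\Vol B(x,s)\ge vs^4\quad(x\in M,\ s\le1)
\]
have finitely many diffeomorphism types.
\end{theorem}

The theorems of Anderson and Cheeger \cite{AC} and of Jiang and Wei \cite{JW} require in addition a bound on Ricci curvature. We smooth the metric by a local Ricci flow, built by the restarting method of Hochard \cite{Hoc} and Simon and Topping \cite{ST}. Smoothing under small critical curvature norm was developed in \cite{CCL,CHL,Mar,LL}, where a Sobolev or entropy bound is assumed. We have to derive the Sobolev inequality along the way.

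Third, we show that a bubble with Euclidean ends is invisible to the trace at scales much larger than its own. It would therefore cause a loss in $a_2$, and this gives (iii).

Section~\ref{sec:heat} proves noncollapsing, Section~\ref{sec:flow} constructs the smoothing, and Section~\ref{sec:necks} counts necks. Section~\ref{sec:finite} proves the finiteness statements and Theorem~\ref{thm:three}. Section~\ref{sec:compact} proves (iii) and Corollary~\ref{cor:conformal}.

\section{The heat trace and volume noncollapsing}\label{sec:heat}

Recall that $a_0=\Vol M$, $a_1=\frac16\int\Scal$, and
\[
 360a_2=\int_M\bigl(5\Scal^2-2|\Ric|^2+2|\Rm|^2\bigr).
\]
For $n=3,4$ the last integrand is at least $|\Rm|^2$. Letting $t\to0$ in \eqref{eq:class} thus gives $\int|\Rm|^2\le360A$.

\begin{theorem}\label{thm:volume}
Let $n\in\{3,4\}$. There are $v,d_0>0$, depending only on $A$, such that every member of $\mathcal M_n(A)$ satisfies $\diam M\le d_0$ and $\Vol B(x,s)\ge vs^n$ for $s\le1$.
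\end{theorem}

Let $p_t(x,y)=e^{-f_t(x,y)}$ be the heat kernel, with all derivatives taken in $y$. Set
\[
 u_t(x)=(4\pi t)^{n/2}p_t(x,x),\qquad H_t=\nabla^2f_t-\frac g{2t},\qquad D_x(t)=\int p_t|H_t|^2\,dy,
\]
and $D(t)=\int D_x(t)\,dx$. The theorem rests on the following inequality.

\begin{proposition}\label{prop:entropy}
On every closed connected $n$-manifold and for every $T>0$,
\begin{multline*}
 \int_M(u_T-1-\log u_T)+\frac14\int_0^{T/8}sD(s)\,ds\\
 \le(4\pi T)^{n/2}\Tr e^{-T\Delta}-a_0-a_1T+\frac{T^2}{60}\int_M|\Ric|^2.
\end{multline*}
\end{proposition}

\begin{proof}
Put
\[
 I_x(t)=\int p_t|\nabla f_t|^2\,dy=\frac n{2t}+\int p_t\tr H_t\,dy,\qquad w(t)=\int\Bigl(I_x(t)-\frac n{2t}\Bigr)dx.
\]
Bochner's formula gives $I_x'=-2\int p\,(|\nabla^2f|^2+\Ric(\nabla f,\nabla f))\,dy$; see \cite{Ni}. Since $\int p_t(x,y)\,dx=1$ for all $y$, the Hessian of this integral vanishes. That is,
\[
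 \int p\,df\otimes df\,dx=\int p\,\nabla^2f\,dx=\frac g{2t}+\int pH\,dx.
\]
Using also $|\nabla^2f|^2=|H|^2+t^{-1}\tr H+n/4t^2$, we find
\[
 (t^2w)'=-6a_1t-2t^2\iint p\bigl(|H|^2+\langle\Ric,H\rangle\bigr)\le-6a_1t+t^2\|\Ric\|_2^2-t^2D.
\]
On a fixed manifold the Li--Yau estimate gives $I_x=O(1/t)$, so $t^2w\to0$. Hence
\begin{equation}\label{eq:w}
 w(t)\le-3a_1+\frac t3\|\Ric\|_2^2-t^{-2}\int_0^ts^2D(s)\,ds.
\end{equation}

For $0<\sigma<T$ let $\lambda=1-\sigma/T$ and $\tau=\lambda\sigma$. In Euclidean space, $p_\tau$ is the law of the Brownian bridge at time $\sigma$. Consider $G(\sigma)=\iint p_\tau f_\sigma$. We have $\tau'=2\lambda-1$ and $\partial_tf=-\Delta f-|\nabla f|^2$. Integration by parts and completion of the square give
\begin{align*}
 G'&=\iint p_\tau\bigl(2\lambda\langle\nabla f_\tau,\nabla f_\sigma\rangle-|\nabla f_\sigma|^2\bigr)\\
 &\le\lambda^2\int I_x(\tau)\,dx=\frac{na_0}2\Bigl(\frac1\sigma-\frac1T\Bigr)+\lambda^2w(\tau).
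\end{align*}
As $\sigma\to T$, $G(\sigma)\to-\int\log p_T(x,x)\,dx$. As $\sigma\to0$, the Cheeger--Yau lower bound for the heat kernel gives
\[
 f_\sigma\le\frac n2\log(4\pi\sigma)+\frac{d^2}{4\sigma}+C_g(\sigma+d),
\]
and Laplacian comparison gives $\int p_\tau d^2\,dy\le2n\tau+o(\tau)$. Thus $G(\sigma)\le\frac{na_0}2(\log(4\pi\sigma)+1)+o(1)$.

Integrate the bound for $G'$, inserting \eqref{eq:w}. Since $\int_0^T\lambda^2=T/3$, $\int_0^T\lambda^2\tau=T^2/20$ and $\lambda/\tau=1/\sigma$, we obtain
\[
 -\int\log u_T\le-a_1T+\frac{T^2}{60}\|\Ric\|_2^2-\int_0^T\sigma^{-2}\int_0^\tau s^2D(s)\,ds\,d\sigma.
\]
If $s\le T/8$ and $2s\le\sigma\le4s$, then $\tau\ge s$. So the double integral is at least $\frac14\int_0^{T/8}sD$. Adding $\int(u_T-1)$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $t\le1/100$. By Proposition~\ref{prop:entropy}, outside a set of volume $CAt^2$ we have
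\[
 u_{2t}(x)\le2,\qquad\int_0^tsD_x(s)\,ds\le1.
\]
Take such an $x$. The derivative of $\int p_t(x,y)d(x,y)\,dy$ is at most $I_x^{1/2}$, and $I_x(s)\le2/s+2D_x(s)^{1/2}$. H\"older's inequality gives $\int p_td\le5\sqrt t$. So $B=B(x,10\sqrt t)$ carries half the mass of $p_t(x,\cdot)$, and $\frac14\le p_{2t}(x,x)\Vol B$. Hence, for a universal $c_0\in(0,1)$ and all $s\le1$,
\begin{equation}\label{eq:bad}
 \Vol\{x:\Vol B(x,s)<c_0s^n\}\le CAs^4\le CAs^n.
\end{equation}

Put $c_1=c_0/300$. Let $s(y)>0$ be the largest number in $(0,1]$ such that $\Vol B(y,s)\ge c_1s^n$ for all $s\le s(y)$. Suppose $\rho<s(y)\le2\rho<1$. Then $\Vol B(y,\rho)\le c_1(2\rho)^n<c_0(\rho/2)^n$. So $B(y,\rho/2)$, whose volume is at least $c_1(\rho/2)^n$, lies in the set \eqref{eq:bad} for $s=\rho/2$. Such points $y$ are therefore covered by $N=N(A)$ balls of radius $\rho$.

Apply this with $\rho,\rho/2,\dots$. The set $\{s(y)\le2\rho\}$ is covered by balls whose diameters add up to at most $4N\rho$. Thus every minimizing segment longer than $4N\rho$ contains a point with $s(y)>2\rho$.

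Now fix $x$ and $s\le1$. If $B(x,s)=M$, its volume is at least $A^{-1}$. Otherwise take a minimizing segment of length $s/2$ from $x$, and $\rho=s/10N$. We find a ball $B(y,\rho)\subset B(x,s)$ of volume at least $c_1\rho^n$. This proves the volume bound. The diameter bound follows by packing unit balls.
\end{proof}

\section{Construction of the smoothing}\label{sec:flow}

From now on the dimension is four, unless stated otherwise.

\begin{theorem}\label{thm:smooth}
For $v>0$ there are $c,C,\delta_0>0$ with the following property. Let $\delta\le\delta_0$, let $(M,g)$ be closed, and let $\varrho>0$ be a $1$-Lipschitz function such that, for all $x$,
\[
 \Vol B(x,s)\ge vs^4\quad(s\le\varrho(x)),\qquad\int_{B(x,\varrho(x))}|\Rm|^2\le\delta^7.
\]
Then $M$ has a metric $\tilde g$ with
\[
 |\nabla^m\Rm_{\tilde g}|\le C\delta\varrho^{-2-m}\quad(m\le2),\qquad\inj_{\tilde g}\ge c\varrho.
\]
Moreover $|\tilde d(x,y)-d(x,y)|\le C\delta^2\varrho(x)$ whenever one of these distances is at most $c\varrho(x)$.
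\end{theorem}

We use a consequence of results of Hochard and Shi, in the form of \cite[Proposition 4.2]{LT}.

\begin{lemma}\label{lem:extend}
There are universal $\alpha>0$ and $\Lambda>1$ with the following property. If $(U,h)$ is possibly incomplete and $|\Rm_h|\le\rho^{-2}$, there is a smooth Ricci flow on $U\times[0,\alpha\rho^2]$ with $|\Rm|\le\Lambda\rho^{-2}$, whose initial metric equals $h$ on $\{x:B_h(x,\rho)\Subset U\}$.
\end{lemma}

In this section constants depend only on $v$, and $\delta$ is small in terms of them. A subscript $t$ refers to $g(t)$, unmarked balls and distances refer to $g$, and $W=|\Rm_{g(t)}|$.

\subsection{The local flow}
Put $K=300+2\sqrt\Lambda$ and
\[
 \ell_k=2^k\ell_0,\qquad t_k=\delta\ell_k^2,\qquad U_k(m)=\{\varrho>m\ell_k\}.
\]
We construct a Ricci flow on $\bigcup_kU_k(K-50)\times[0,t_k]$, starting at $g$, with $W\le\delta/t$. For every $k$, every $x\in U_k(K)$ and $t\le t_k$, it will satisfy:
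\begin{enumerate}
\item[(a)] $\int_{B(x,\ell_k)}W^2\,dV_t\le\delta^6$;
\item[(b)] $|d_t(x,y)-d(x,y)|\le\delta^2\ell_k$ if one of these distances is at most $\ell_k$;
\item[(c)] $W(x,t)\le\delta^3/t$ and $\inj_{t_k}(x)\ge\iota\ell_k$.
\end{enumerate}
The constant $\iota=\iota(v)\le1$ is fixed in Step 4. For $k=0$ use the Ricci flow of $M$. Choose $\ell_0$ so small that $U_0(4K)=M$, that (a)--(c) hold, and that the metrics $g(t)$, $t\le t_0$, agree within a factor $2$.

Suppose the construction is complete up to level $k$, and rescale so that $\ell_k=1$ and $t_k=\delta$. By subdividing geodesics, (b) extends to distances up to $K$, with error $C\delta^2$, away from the boundary of $U_k(K)$.

Apply Lemma~\ref{lem:extend} to $(U_k(K),g(t_k))$ with $\rho=2\sqrt\Lambda$. This continues the flow to time $t_{k+1}=4\delta$ on $U_{k+1}(K-50)=U_k(2K-100)$, with $W\le\frac14\le\delta/t$ on the new interval. There the metrics agree with $g(t_k)$ within a factor $e^{C\delta}$.

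Fix $x\in U_{k+1}(K)$ and write $B(R)=B(x,R)$. We verify (a)--(c) at $x$.

\smallskip\noindent\emph{Step 1: the Sobolev inequality.}
Let $i\le k$, $s\le t_i$, $y\in B(100)$, and let $\mathcal B=B_{t_i}(y,\iota\ell_i/2)\subset B(y,\ell_i)$. In the metric $g(t_i)$ this ball is uniformly bilipschitz to a Euclidean ball. Put $Z=\int_s^{t_i}W\,dt\le\delta\log(t_i/s)$. Then $g(s)$ and $g(t_i)$ agree within the factor $e^{CZ}$. For fixed $p$ and small $\delta$, (a) gives
\[
 -\frac d{ds}\int_{\mathcal B}e^{pZ}dV_{t_i}=p\int_{\mathcal B}We^{pZ}dV_{t_i}\le C_p(t_i/s)^{1/2}\delta^3\ell_i^2.
\]
Hence
\begin{equation}\label{eq:exp}
 \int_{\mathcal B}(e^{pZ}-1)\,dV_{t_i}\le C_p\delta^4\ell_i^4.
\end{equation}
In $g(t_i)$ we have the Sobolev--Poincar\'e inequality $\inf_b\|\phi-b\|_{12/5}\le C\|\nabla\phi\|_{3/2}$ on $\mathcal B$. H\"older's inequality and \eqref{eq:exp}, applied on both sides, give
\begin{equation}\label{eq:poincare}
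 \inf_b\int_{\mathcal B}|\phi-b|^2dV_s\le C\ell_i^2\int_{\mathcal B}|\nabla\phi|_s^2dV_s,\qquad\Vol_s\mathcal B\asymp\ell_i^4.
\end{equation}
For the least $i$ with $t_i\ge s$, the metrics $g(s)$ and $g(t_i)$ are uniformly equivalent. So the same estimates hold on all smaller $g(t_i)$-balls, with $\ell_i$ replaced by the radius.

Sum over a cover with bounded overlap at any scale $\rho\le1$. For $\phi$ supported in $B(100)$ and $s\le t_k$ we get, in the metric $g(s)$,
\[
 \|\phi\|_2^2\le C\rho^2\|\nabla\phi\|_2^2+C\rho^{-4}\|\phi\|_1^2.
\]
Optimizing in $\rho$ gives the Nash inequality. It is equivalent \cite{BCLS} to
\begin{equation}\label{eq:sobolev}
 \|\phi\|_4^2\le C\bigl(\|\nabla\phi\|_2^2+\|\phi\|_2^2\bigr).
\end{equation}

\smallskip\noindent\emph{Step 2: the energy.}
For a time-independent cutoff $\psi$, the evolution of curvature gives
\begin{equation}\label{eq:evolution}
 \frac d{dt}\int\psi^2W^2\le-\int\psi^2|\nabla\Rm|^2+C\int|\nabla\psi|^2W^2+C\int\psi^2W^3.
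\end{equation}
By (b), (c) and volume comparison in $g(t_k)$, the ball $B(100)$ is covered by $C$ unit balls. So $\int_{B(100)}W^2\le C\delta^6$ for $t\le t_k$. If $\psi$ is supported there, the cubic term is at most $C\delta^3\|\psi W\|_4^2$, and \eqref{eq:sobolev} absorbs it:
\begin{equation}\label{eq:energy}
 \frac d{dt}\int\psi^2W^2+\frac12\int\psi^2|\nabla\Rm|^2\le C\int(|\nabla\psi|^2+\psi^2)W^2\qquad(t\le t_k).
\end{equation}
Take $0\le\psi\le1$ equal to one on $B(80)$, supported in $B(90)$, with $|\nabla\psi|_{t_k}\le1$. Then $|\nabla\psi|_t^2\le(t_k/t)^{1/2}$. The initial energy is at most $\delta^7$, and the interval has length $\delta$. Thus $\int_{B(80)}W^2\le C\delta^7$ for $t\le t_k$.

On $[t_k,t_{k+1}]$ take a similar cutoff between $B(60)$ and $B(70)$, and let $e_m=\int_{B(70)}\psi^{2m}W^2$. Since $W\le1$, we have $e_0\le C$, and \eqref{eq:evolution} gives $e_m'\le C_me_{m-1}$. Also $e_m(t_k)\le C\delta^7$. Seven integrations over an interval of length $3\delta$ yield
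\begin{equation}\label{eq:improved}
 \int_{B(60)}W^2\,dV_t\le C\delta^7\qquad(0\le t\le t_{k+1}).
\end{equation}
This proves (a).

\smallskip\noindent\emph{Step 3: curvature and distances.}
Let $y\in B(50)$ and $0<t\le t_{k+1}$. On $B_t(y,\sqrt t)\times[t/2,t]$ the metrics are uniformly bilipschitz to a Euclidean one, and $(\partial_t+\Delta)W^2\le Ct^{-1}W^2$. The parabolic mean value inequality gives
\begin{equation}\label{eq:mean}
 W^2(y,t)\le Ct^{-3}\int_{t/2}^t\int_{B_t(y,\sqrt t)}W^2\,dV_s\,ds.
\end{equation}
By \eqref{eq:improved}, $W(y,t)\le C\delta^{7/2}/t\le\delta^3/t$.

Let $\gamma$ be a minimizing $g(t)$-geodesic from $x$ of length at most $10$. By level $k$ it stays in $B(50)$. It meets any ball of radius $\sqrt t$ in length at most $2\sqrt t$. Integrating \eqref{eq:mean} along $\gamma$ gives $\int_\gamma W^2\le C\delta^7t^{-3/2}$. Hence $|\partial_td_t(x,y)|\le C\delta^{7/2}t^{-3/4}$ for the points $y$ in question. Integration in $t$ proves (b).

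\smallskip\noindent\emph{Step 4: the injectivity radius.}
By \eqref{eq:improved}, $|\partial_t(\Vol_tB(1))^{1/2}|\le C\delta^{7/2}$. So at time $t_{k+1}$ the ball $B_t(x,2)\supset B(1)$ has volume at least $v/2$. Also $W\le1$ on $B(100)$ at that time. The Cheeger--Gromov--Taylor estimate \cite{CGT} gives $\inj_{t_{k+1}}(x)\ge2\iota$, with $\iota$ depending only on $v$. This completes the induction.

\subsection{Gluing the time slices}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By (c) and Shi's local derivative estimates, $|\nabla^m\Rm|\le C_m\delta^3t^{-1-m/2}$ on $U_k(K+1)\times(0,t_k]$. Work at scale $\ell_k$ in the metric $g(t_k)$. Then $\Rm$ is $O(\delta)$ in $C^2$ and bounded in $C^4$. On $U_k(3K)$, the difference $g(t_{k+1})-g(t_k)$ is $O(\delta^3)$ in $C^0$ and $O(\delta)$ in $C^4$.

Choose smooth $0\le\eta_k\le1$, supported in $U_k(2K)$, equal to one on $U_k(3K)$, and bounded in $C^4$ at scale $\ell_k$. Set
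\[
 \tilde g=\sum_k(\eta_k-\eta_{k+1})g(t_k).
\]
Where $4K\ell_k\le\varrho\le8K\ell_k$, this equals $g(t_k)+\eta_{k+1}(g(t_{k+1})-g(t_k))$. The assertions follow from (b), (c) and \cite{CGT}.
\end{proof}

\section{Counting necks}\label{sec:necks}

\begin{theorem}\label{thm:necks}
For each $\iota>0$ there is $\beta>0$ with the following property. Fix $N$, and consider closed connected four-manifolds with a set $P$ of between $1$ and $N$ points such that $r=d(\cdot,P)$ satisfies
\[
 |\nabla^m\Rm|\le\beta r^{-2-m}\quad(m\le2),\qquad\inj\ge\iota r.
\]
These manifolds have finitely many diffeomorphism types.
\end{theorem}

It is essential that $\beta$ does not depend on $N$. Constants in this section depend only on $\iota$, unless indicated.

On $M\setminus P$ use the complete metric $r^{-2}g$, with balls $\hat B$ and measure $\mu=r^{-4}dV$. Then $\mu(\hat B(x,\frac12))\ge c$ and $\mu(\hat B(x,R))\le C(R)$. Riccati comparison along shortest geodesics to $P$ gives $\nabla^2(r^2/2)\le(1+C\beta)g$ in the barrier sense. Define
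\[
 \nu(\psi)=\int r^{-3}\langle\nabla r,\nabla\psi\rangle\,dV
\]
for compactly supported Lipschitz $\psi$. As a distribution, $\nu=r^{-4}(4+\Delta(r^2/2))\,dV$. So $\nu'=\nu+C_0\beta\mu$ is a nonnegative measure, for a universal $C_0$.

Take a pointed sequence with $\beta\to0$, scaled so that $r=1$ at the base points. A subsequence converges in $C^3$, on all $\hat B$-balls, to what we call a \emph{flat model}. This is a connected flat manifold with a function $r>0$ such that $r^{-2}g$ is complete, $\inj\ge\iota r$, $\nabla^2(r^2/2)\le g$, and $|\nabla r|=1$ almost everywhere. Semiconcavity gives almost everywhere convergence of $\nabla r$. Hence $\nu$ converges too, and $\nu\ge0$ in the limit. Rescaled pointed limits of flat models are again flat models.

If $\nu=0$ on a flat model, then $r^2/2$ is smooth and its Hessian is $g$. The model is then a cone over a complete manifold of curvature one. So it is $C_\Gamma$ with $r=|x|$, and $|\Gamma|\le C(\iota)$.

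Fix a sufficiently small $\epsilon_*=\epsilon_*(\iota)$. A \emph{$k$-neck} is an embedding $\phi$ of $\{\frac18<|x|<8\}\subset C_\Gamma$, with $|\Gamma|\le C(\iota)$, such that $4^{-k}\phi^*g$ is $\epsilon_*$-close to the flat metric in $C^3$ and $2^{-k}r\circ\phi$ is $\epsilon_*$-close to $|x|$. Its \emph{core} is the part of its image where $2^k\le r\le2^{k+1}$.

A connected set which meets a core, and on which $2^{k-2}\le r\le2^{k+2}$, stays in the image of that neck. It follows that the cores of two $k$-necks are equal or disjoint. It also follows that a core meets at most one core at level $k+1$ and at most one at level $k-1$. So the cores form maximal \emph{chains} $\dots,Q_k,Q_{k+1},\dots$. Normal coordinates give one infinite chain converging to each point of $P$, and all other ends of chains are finite.

Let $\Omega\subset M\setminus P$ be the complement of all cores. Each finite end of a chain lies within bounded distance of $\Omega$. Let $q$ be the size of a maximal $1$-separated subset of $\Omega$ in the metric $r^{-2}g$. The $R$-neighborhood of $\Omega$ has $\mu$-measure at most $C(R)q$. Since each chain has a finite upper end, there are at most $Cq$ chains.

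Fix a smooth increasing $h$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define the flux through a core by
\[
 \Phi(Q_k)=\int_{Q_k}2^{-k}h'(2^{-k}r)\,r^{-3}\,dV.
\]
It is within $C\epsilon_*$ of $2\pi^2/|\Gamma|$. For small $\epsilon_*$, the order $|\Gamma|$ is constant along a chain. For $k<l$, the function equal to $h(2^{-k}r)-h(2^{-l}r)$ on $Q_k\cup\dots\cup Q_l$ and zero elsewhere has $\nu$-integral $\Phi(Q_k)-\Phi(Q_l)$.

\begin{lemma}\label{lem:count}
If $\beta$ is small in terms of $\iota$, then $q\le CN$.
\end{lemma}

\begin{proof}
There are $R_0,c_0>0$ such that, for small $\beta$, $\nu'(\hat B(y,R_0))\ge c_0$ for all $y\in\Omega$. Otherwise a sequence of counterexamples would converge to a flat model with $\nu=0$. This is a cone, so the base points would lie in cores. By bounded overlap, the $R_0$-neighborhood of $\Omega$ has $\nu'$-measure at least $c_1q$.

Next let $\eta>0$. We claim that, for $J$ large and $\beta$ small, a core at least $J$ steps from the ends of its chain satisfies
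\begin{equation}\label{eq:flux}
 \bigl|\Phi-2\pi^2/|\Gamma|\bigr|<\eta.
\end{equation}
If not, we obtain a flat model consisting of one doubly infinite chain, with a core whose flux is not $2\pi^2/|\Gamma|$. There $\Phi(Q_k)$ is bounded and nonincreasing in $k$. So the rescaled limits as $k\to\pm\infty$ have $\nu=0$ and are cones. Their fluxes have the form $2\pi^2/|\Gamma'|$ and are $C\epsilon_*$-close to $2\pi^2/|\Gamma|$, so they equal it. Thus $\Phi$ is constant, a contradiction. Note that this argument shows that such a model has $\nu=0$, and is a cone.

Increase $J$ so that the cores in \eqref{eq:flux} avoid the $R_0$-neighborhood of $\Omega$. Define $\psi_0$ as follows. On each chain with more than $2J+2$ cores, let $Q_l$ be the core $J$ steps from the upper end. Let $Q_k$ be the core $J$ steps from the lower end, if that end is finite. Put $\psi_0=h(2^{-l}r)$ on $Q_l$, $\psi_0=1-h(2^{-k}r)$ on $Q_k$, and $\psi_0=0$ between them. On an infinite chain put $\psi_0=0$ below $Q_l$. Elsewhere put $\psi_0=1$.

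The support of $\psi_0$ lies in the $CJ$-neighborhood of $\Omega$. Its gradient is supported in the chosen cores. Therefore
\[
 c_1q-C(J)\beta q\le\nu(\psi_0)\le(2\pi^2+\eta)N+C\eta q.
\]
Choose $\eta$, then $J$, then $\beta$, to absorb the two error terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necks}]
Choose a smooth $\bar r\asymp r$ on $M\setminus P$ with $|\nabla^i\bar r|\le Cr^{1-i}$ for $i\le2$. Then $\bar g=\bar r^{-2}g$ has bounded curvature and injectivity radius bounded below.

Consider a chain with at least ten cores. By compactness, for small $\epsilon_*$ the transition map between consecutive necks is $C^3$-close to a dilation composed with an isometry of cross-sections. Compose the necks successively with such isometries, and patch them with cutoffs. The errors do not accumulate, since each neck is changed only by an isometry before patching. On an infinite chain, start from normal coordinates at the point of $P$.

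We obtain an embedded cylinder $S^3/\Gamma\times I$ covering the chain, apart from a bounded number of cores at its finite ends. It is embedded because points with the same image have nearly the same radial coordinate. On it, $\bar g$ is uniformly equivalent to the product metric and has bounded $C^2$ norm. Distinct chains give disjoint cylinders.

Interpolate between $\bar g$ and the product metric near the finite ends of each cylinder. If $I$ is finite, shorten the product part to length one. If $I$ is infinite, the product part together with its point of $P$ is a standard smooth ball. Give this ball a fixed rotationally symmetric metric which is a product near the boundary.

The result is a metric on $M$ with bounded curvature, injectivity radius bounded below, and volume at most $Cq\le CN$. Its diameter is therefore bounded, and Cheeger's finiteness theorem \cite{Pet} applies.
\end{proof}

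\section{The proof of finiteness}\label{sec:finite}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Fix a small $\delta$ and define the $1$-Lipschitz function
\[
 \mathfrak r(x)=\sup\Bigl\{s\le1:\int_{B(x,s)}|\Rm|^2\le\delta^7\Bigr\}.
\]
Choose $x_1,x_2,\dots$ in turn, with $x_i$ minimizing $\mathfrak r$ among the points $x$ such that $d(x,x_m)\ge\mathfrak r(x)+\mathfrak r(x_m)$ for all $m<i$. The balls $B(x_i,\mathfrak r(x_i))$ are disjoint, and each one with $\mathfrak r(x_i)<1$ has energy $\delta^7$. So the process ends with a set $P$ of at most $N=1+A\delta^{-7}$ points. By minimality, $d(x,P)\le2\mathfrak r(x)$ for all $x$. Put
\[
 r_0=\mathfrak r(x_1),\qquad\varrho=\tfrac13(r_0+d(\cdot,P))\le\mathfrak r.
\]

Let $\tilde g$ be given by Theorem~\ref{thm:smooth}, and let $r=\tilde d(\cdot,P)$. Divide a shortest $g$-geodesic to $P$ into steps of length $c\varrho$. The distance estimate gives $r\le2d(\cdot,P)+r_0\le6\varrho$. The same argument for a $\tilde g$-geodesic gives $\varrho\le C(r_0+r)$.

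Thus $\tilde g$ satisfies the hypotheses of Theorem~\ref{thm:necks}, with $\iota=c/6$ and $\beta=C\delta$. Since $c$ and $C$ depend only on $v$, that theorem applies once $\delta$ is small.
\end{proof}

Theorem~\ref{thm:volume} gives Theorem~\ref{thm:main}(i). After rescaling by $d_0$, Theorem~\ref{thm:finite} gives (ii). Both hold for all of $\mathcal M_4(A)$.

We next use the higher heat coefficients. In any dimension and for $m\ge1$,
\[
 (-1)^ma_{m+2}=\int\bigl(\alpha_m|\nabla^m\Scal|^2+\beta_m|\nabla^m\Ric|^2\bigr)+\text{remainder},\qquad\alpha_m,\beta_m>0,
\]
where each term of the remainder has at least three curvature factors \cite{BGO}. By the Bianchi identities, $\int|\nabla^m\Rm|^2$ equals $\int(4|\nabla^m\Ric|^2-|\nabla^m\Scal|^2)$ up to terms of the same kind. Such a term has $2k$ derivatives in total, with $k<m$. If $|\Rm|\le1$, integration by parts and Hamilton's interpolation inequalities \cite[\S12]{Ham} bound it by $C\|\nabla^k\Rm\|_2^2$. By induction, for $n=3,4$,
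\begin{equation}\label{eq:higher}
 |\Rm|\le1\quad\Longrightarrow\quad\|\nabla^m\Rm\|_2^2\le C_m\sum_{i=2}^{m+2}|a_i|.
\end{equation}
The following rescaling argument is the one used in \cite[\S2]{LWZ}, with noncollapsing in place of a bound on $\ell(g)$.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Suppose $\kappa=\max|\Rm|\ge1$. By Theorem~\ref{thm:volume} and \cite{CGT}, the metric $\kappa g$ has injectivity radius at least $c(A)$. Its heat coefficients are $\kappa^{3/2-i}a_i$. The local embedding $H^2\subset L^\infty$ and \eqref{eq:higher} give $1\le C(A)\kappa^{-1/2}$. So the curvature of $g$ is bounded. Applying \cite{CGT} to $g$ bounds $\inj(g)$ from below, and $\ell(g)\ge2\inj(g)$.
\end{proof}

\begin{lemma}\label{lem:concentrate}
If a sequence in $\mathcal I$ has no smoothly convergent subsequence, there are $c>0$, points $x_j$ and radii $s_j\to0$ with $\int_{B(x_j,s_j)}|\Rm|^2\ge c$.
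\end{lemma}

\begin{proof}
Let $\kappa_j=\max|\Rm_{g_j}|$. If a subsequence of $\kappa_j$ is bounded, then (i), \cite{CGT} and \eqref{eq:higher} bound the injectivity radius, the diameter and all derivatives of curvature. The Cheeger--Gromov theorem then gives smooth convergence. So $\kappa_j\to\infty$.

The metrics $\kappa_jg_j$ have injectivity radius bounded below. By \eqref{eq:higher}, their curvature is bounded in $H^3$, so $|\Rm|$ is uniformly H\"older. Thus the unit ball about a maximum point has energy at least $c$.
\end{proof}

\section{The proof of the compactness alternative}\label{sec:compact}

Take a sequence as in Lemma~\ref{lem:concentrate}, scaled to have diameter at most one. Make the constructions of Section~\ref{sec:finite}, with $\delta^7$ less than the constant of that lemma. Then $r_0\to0$. We may take $\epsilon_*$ and $\delta$ as small as we like in terms of $v$. We omit the index $j$ and pass freely to subsequences. Necks refer to $\tilde g$.

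By Lemma~\ref{lem:count}, $\log r$ maps $\Omega$ into boundedly many intervals of bounded length. So there are a fixed $L_0$ and numbers $L\to\infty$, with $Lr_0\to0$, such that $\Omega$ does not meet
\begin{equation}\label{eq:range}
 \{L_0r_0\le r\le Lr_0\}.
\end{equation}

\begin{proposition}\label{prop:orbifold}
For large $j$, some chain crossing \eqref{eq:range} has $\Gamma\ne\{1\}$.
\end{proposition}

We prove this in Sections 6.1--6.3, assuming to the contrary that all these chains have trivial group. Constants may now depend on the spectrum, on $\delta$ and on $L_0$, but not on $j$.

\subsection{A local trace formula}
Fix an even Schwartz function $\varphi$ whose Fourier transform is supported in $(-1,1)$, with
\[
 \varphi(0)=1,\qquad\int_0^\infty s\varphi(s)\,ds=\int_0^\infty s^3\varphi(s)\,ds=0.
\]
A combination of three dilates of a nonnegative such function will do. The two integrals are the coefficients of $a_1\rho^{-2}$ and $a_0\rho^{-4}$ in the expansion of $\Tr\varphi(\rho\sqrt\Delta)$, up to constants \cite{DG}. So on each fixed closed four-manifold
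\begin{equation}\label{eq:a2}
 16\pi^2\Tr\varphi(\rho\sqrt\Delta)\to a_2\qquad(\rho\to0).
\end{equation}
Define $F(1+s^2)=\varphi(s)$. For an orthonormal eigenbasis $\xi_i$ of $1+\Delta$, with eigenvalues $\lambda_i$, put
\[
 \tau=\sum F'(\lambda_i)\,d\xi_i\otimes d\xi_i,\qquad\sigma=\sum F'(\lambda_i)\,d(\xi_i^2).
\]

\begin{lemma}\label{lem:local}
There are $m$ and $C$ such that every closed four-manifold with $\inj\ge2$ and $\|\Rm\|_{C^m}\le1/C$ satisfies $\|\tau\|_2+\|\sigma\|_2\le C\|\Rm\|_{H^m}$ and
\[
 |16\pi^2\Tr\varphi(\sqrt\Delta)-a_2|\le C\|\Rm\|_{H^m}\bigl(\|\nabla\Rm\|_{H^m}+\|\Rm\|_{C^m}\|\Rm\|_{H^m}\bigr).
\]
\end{lemma}

\begin{proof}
The Fourier transforms of $\varphi(s)$ and $\varphi'(s)/s$ are supported in $(-1,1)$. By finite propagation speed, $\tau(x)$, $\sigma(x)$ and $e(x)=\varphi(\sqrt\Delta)(x,x)$ depend only on the metric in $B(x,1)$. Transplant this ball to a torus and differentiate the resolvent with respect to the metric. This shows that the three quantities are $C^3$ functions of the metric coefficients in $C^k$, for some fixed $k$.

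For an orthonormal frame $\mathsf e$ at $x$, let $\mathcal R_{\mathsf e}(z)$ be the curvature at $\exp_x(\mathsf ez)$ in the radially parallel frame. By the Jacobi equation, the metric in normal coordinates depends smoothly on $\mathcal R_{\mathsf e}\in C^k$.

In flat space $\sigma=0$, and $\tau=0$ because $\int_0^\infty s^3\varphi=0$. So $|\tau|+|\sigma|\le C\|\mathcal R_{\mathsf e}\|_{C^k}$. With $m=k+3$, local Sobolev embedding gives the first estimate.

Next expand
\[
 e(x)=c_0+\mathcal L(\mathcal R_{\mathsf e})+\mathcal Q(\mathcal R_{\mathsf e})+O(\|\mathcal R_{\mathsf e}\|_{C^k}^3),
\]
with $\mathcal L$ linear and $\mathcal Q$ quadratic, and integrate over the frame bundle. Parallel transport along geodesics preserves its measure. Hence the integral of $\mathcal R_{\mathsf e}(z)$ is independent of $z$ and $O(4)$-invariant, and the linear term contributes $c_1a_1$. In the quadratic term, replace $\mathcal R_{\mathsf e}$ by the constant $\mathcal R_{\mathsf e}(0)$. Up to the stated error, the trace is then $c_0a_0+c_1a_1+\int\mathcal Q_0(\Rm)$ for a universal quadratic form $\mathcal Q_0$. Apply this to dilates of a fixed manifold and compare with \eqref{eq:a2}. We find $c_0=c_1=0$ and $16\pi^2\int\mathcal Q_0(\Rm)=a_2$.
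\end{proof}

\subsection{Removing the first bubbles}
From here on, $W^2$ denotes the integrand of $a_2$. It is a parallel positive definite form in $\Rm$, so \eqref{eq:evolution}--\eqref{eq:energy} and \eqref{eq:mean} remain valid. We write $a\ll b$ for $a/b\to0$.

Cover $M$ by $\tilde g$-balls of radius $c\varrho$, with bounded overlap, whose halves still cover. We call these Whitney balls. By Lemma~\ref{lem:count}, boundedly many of them occur at each dyadic scale. Since the total energy is bounded, we can choose $r_0\ll b\ll b'\ll Lr_0$ such that the energy $e$ of $g$ on $\{b\le\varrho\le b'\}$ tends to zero.

Choose $k$ with $\ell_k\asymp b'$ and $\{\varrho\ge b'/16\}\subset U_k(4K)$. Let $\psi$ vanish on $\{\varrho\le b'/16\}$ and equal one on $\{\varrho\ge b'/8\}$, with $|\nabla\psi|_{t_k}\le C/\ell_k$. Put $E(t)=\int\psi^2W^2\,dV_t$. Apply \eqref{eq:energy} to $\theta_i\psi$, where $\sum\theta_i^2=1$ is a partition of unity at scale $\ell_k$ in $g(t_k)$. Summing gives
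\[
 E'+\frac12\int\psi^2|\nabla\Rm|^2\le C\ell_k^{-2}(t_k/t)^{1/2}(E+1).
\]
The ball $B(x_1,r_0)$ has definite energy and lies outside the support of $\psi$. So there is a fixed $c_*>0$ with
\begin{equation}\label{eq:loss}
 E(t)\le a_2-c_*+o(1)\quad(t\ll t_k),\qquad\int_0^{t_k}\!\int\psi^2|\nabla\Rm|^2\le C.
\end{equation}
We can therefore pick $s=t_i$ with $b^2\ll s\ll b'^2$ such that $\kappa=\int_{s/2}^s\int\psi^2|\nabla\Rm|^2\to0$.

Choose $\rho$ with $\rho^2/s\to\infty$ so slowly that $\rho\ll b'$ and $(\rho^2/s)^m(e+\kappa)\to0$ for every $m$. Rescale so that $\rho=1$. Then $s\to0$. The original value of $\rho$ tends to zero and the spectrum is fixed, so \eqref{eq:a2} gives
\begin{equation}\label{eq:true}
 16\pi^2\Tr\varphi(\sqrt{\Delta_g})\to a_2.
\end{equation}

Fix a small $R>0$. On a Whitney ball of scale $\ell$, iterate \eqref{eq:energy} with $2m$ nested cutoffs. The energy at time $t$ is then at most $C_m$ times the sum of the initial energy on a slightly larger ball and $(t/\ell^2)^m$. Summing over scales, for $t\le s$ the energy on $\{R/C\le\varrho\le b'/4\}$ is at most $C_{m,R}(e+s^m)$.

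Apply interior parabolic estimates at scale $\sqrt s$, to $\Rm$ in this region and to $\nabla\Rm$ beyond it. For each $m\ge1$, the tensor $\nabla^m\Rm_{g(s)}$ tends to zero on $\{\varrho\ge R/C\}$, both in $L^2$ and uniformly. The curvature itself tends to zero uniformly. Near the centers this follows from the small energy. Beyond them it follows from \eqref{eq:loss}, since balls of large radius have large volume.

Now consider one of the boundedly many necks at scale $R$. By (b) and \eqref{eq:poincare}, the metric $g(s)$ is noncollapsed on it and has nearly the same local distances as a Euclidean annulus. So it converges smoothly to a flat manifold.

The annulus is simply connected, because $\Gamma$ is trivial. A fine triangulation of it transfers to the limit, with each simplex inside a Euclidean ball. Hence the limit has trivial holonomy and has a developing map into $\R^4$. By the comparison of distances, this map is uniformly close to a rigid motion of the annulus. It is injective on balls of a definite size, so it is an embedding on a slightly smaller annulus.

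We may therefore cut each of these necks along a sphere, discard the part of $M$ where $r$ is smaller, and attach Euclidean balls. Interpolating the metrics gives a closed manifold $(M_0,g_0)$, possibly disconnected. It agrees with $(M,g(s))$ outside a set of volume $CR^4$, and satisfies
\[
 \|\Rm\|_{C^m}+\|\nabla\Rm\|_{H^m}\to0,\qquad a_2(g_0)\le a_2-c_*+o(1).
\]
Following the chains outward shows that balls of any fixed radius $R'\ge1$ have volume at least $cR'^4$ for large $j$. So $\inj(g_0)\to\infty$ by \cite{CGT}. Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:model}
 16\pi^2\Tr\varphi(\sqrt{\Delta_{g_0}})\le a_2-c_*+o(1).
\end{equation}

\subsection{Comparison of the traces}
We show that the traces in \eqref{eq:true} and \eqref{eq:model} differ by at most $CR^{1/7}+o(1)$, with $C$ independent of $R$. For small $R$ this is a contradiction, and Proposition~\ref{prop:orbifold} follows.

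\smallskip\noindent\emph{Step 1: eigenfunctions of $g$.}
Summing \eqref{eq:sobolev} at time zero over Whitney balls gives
\[
 \|f\|_4^2\le C\int(|\nabla f|^2+\varrho^{-2}f^2).
\]
Each Whitney ball of scale $\ell\le1$ is joined to one of unit scale by overlapping Whitney balls of scales at least $\ell/C$. Indeed, $\{r\le L_0r_0\}$ meets boundedly many balls and $M$ is connected, and from there we follow a chain outward.

Let $\epsilon_i$ be the $L^2$ norm of $\nabla f$ on the Whitney balls of scale $2^i$. By \eqref{eq:poincare}, the mean of $f$ on a ball of scale $\ell$ is at most
\[
 C\sum_{\ell/C\le2^i\le C}2^{-i}\epsilon_i+C\|f\|_2
\]
in absolute value. Squaring, multiplying by $\ell^2$ and summing gives $\int\varrho^{-2}f^2\le C\int(|\nabla f|^2+f^2)$.

So $(M,g)$ has a uniform Sobolev inequality, and hence $p_t\le Ct^{-2}$ for $t\le1$. Let $\zeta_k$ and $\mu_k$ be the eigenfunctions and eigenvalues of $1+\Delta_g$. Unit balls have bounded volume, so the heat kernel bound and Caccioppoli's inequality give
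\begin{equation}\label{eq:density}
 \sum\mu_k^{-3}\zeta_k^2\le C,\qquad\sum\mu_k^{-4}\int_{B(x,1)}|d\zeta_k|^2\le C.
\end{equation}

\smallskip\noindent\emph{Step 2: the size of the perturbation.}
Let $\chi$ be a smooth cutoff supported where $g_0=g(s)$. Take it equal to one outside a set of volume $CR^4$, with $|d\chi|_{g_0}\le C/R$. On its support put
\[
 Z=\int_0^sW\,dt,\qquad\omega=\frac12\int_0^s\Scal\,dt,
\]
so that $dV_g=e^{2\omega}dV_{g_0}$. For a large universal $C_1$ define
\[
 Y=\chi Ze^{C_1Z},\qquad X=e^{C_1Z}(|d\chi|+\chi|d\omega|).
\]
Unmarked norms now refer to $g_0$. Let $B$ range over a cover of $M_0$ by unit balls with bounded overlap, intersected with the support of $\chi$.

For $t\le s$ the total energy near that support is bounded. By \eqref{eq:mean}, the corresponding gradient estimate and interpolation, for $i=0,1$ and $p\ge2$,
\[
 \Bigl(\sum_B\|\nabla^i\Rm(t)\|_{L^p(B)}^2\Bigr)^{1/2}\le C(s/t)^{1/20}\,t^{-1-i/2+2/p}.
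\]
The first factor accounts for the change from $g(t)$ to $g(s)$. Take $(i,p)=(0,8)$ and $(1,\frac72)$, and integrate in $t$. We get
\[
 \sum_B\bigl(\|Z\|_{L^8(B)}^2+\|d\omega\|_{L^{7/2}(B)}^2\bigr)\to0.
\]
By \eqref{eq:exp}, the required powers of $e^Z$ have bounded integral on each $B$. Also $\|d\chi\|_{7/2}\le CR^{1/7}$, and boundedly many $B$ meet the support of $d\chi$. Thus
\begin{equation}\label{eq:theta}
 \Theta:=\Bigl(\sum_B\|Y\|_{L^4(B)}^2+\|X\|_{L^3(B)}^2\Bigr)^{1/2}\le CR^{1/7}+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: a second-order expansion.}
Let $\xi_i,\lambda_i$ be the eigenfunctions and eigenvalues of $1+\Delta_{g_0}$. Define $J:L^2(g_0)\to L^2(g)$ by $J\xi=\chi e^{-\omega}\xi$. Then $J^*\zeta=\chi e^\omega\zeta$, and both $JJ^*$ and $J^*J$ are multiplication by $\chi^2$. With $c_{ik}=\langle J\xi_i,\zeta_k\rangle$,
\begin{equation}\label{eq:klein}
 \Tr\chi^2F(1+\Delta_g)-\Tr\chi^2F(1+\Delta_{g_0})=\sum_{i,k}(F(\mu_k)-F(\lambda_i))c_{ik}^2.
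\end{equation}
By \eqref{eq:density} and the bounded geometry of $g_0$, dropping $\chi^2$ costs at most $CR^4$.

We have $(\mu_k-\lambda_i)c_{ik}=\mathcal D(\xi_i,\zeta_k)$, where
\[
 \mathcal D(\xi,\zeta)=\int\langle dJ\xi,d\zeta\rangle_g\,dV_g-\int\langle d\xi,dJ^*\zeta\rangle_{g_0}\,dV_{g_0}.
\]
Expanding the derivatives gives
\[
 |\mathcal D(\xi,\zeta)|\le C\int\bigl(Y|d\xi||d\zeta|_g+X|\xi||d\zeta|_g+X|d\xi||\zeta|\bigr)e^\omega\,dV_{g_0}.
\]
Since $F$ is rapidly decreasing, for $\lambda,\mu\ge1$ we have
\[
 |F(\mu)-F(\lambda)-F'(\lambda)(\mu-\lambda)|\le C(\mu-\lambda)^2(\lambda^{-4}\mu^{-1}+\mu^{-4}\lambda^{-2}).
\]
To see this, treat $\mu\ge2\lambda$, $\lambda\ge2\mu$ and the remaining range separately.

The first error term in \eqref{eq:klein} is
\[
 \sum_i\lambda_i^{-4}\|\mathcal D(\xi_i,\cdot)\|_{H^{-1}(g)}^2\le C\int(Y^2+X^2)\le C\Theta^2,
\]
because $\sum\lambda_i^{-4}(\xi_i^2+|d\xi_i|^2)$ is bounded.

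The second is $\sum_k\mu_k^{-4}\|\mathcal D(\cdot,\zeta_k)\|_{H^{-2}(g_0)}^2$. On each $B$ we have $H^2\subset W^{1,4}\cap L^6$. By H\"older's inequality, the $k$th squared norm is at most
\[
 C\sum_B\bigl(\|Y\|_{L^4(B)}^2+\|X\|_{L^3(B)}^2\bigr)\int_B|d\zeta_k|_g^2\,dV_g+C\int X^2\zeta_k^2\,dV_{g_0}.
\]
Here the factor $e^\omega$ in the last term is absorbed by increasing $C_1$. By \eqref{eq:density}, the second error is also at most $C\Theta^2$.

It remains to estimate the linear term $\sum_iF'(\lambda_i)\mathcal D(\xi_i,J\xi_i)$. With $\vartheta=d\chi-\chi\,d\omega$,
\[
 \mathcal D(\xi,J\xi)=\int\bigl(|\chi\,d\xi+\xi\vartheta|_g^2-\langle d\xi,d(\chi^2\xi)\rangle_{g_0}\bigr)\,dV_{g_0}.
\]
Summing over $i$ before taking absolute values bounds the linear term by
\[
 C\int(Y|\tau|+X|\sigma|+X^2)\le C(\Theta+\Theta^2),
\]
where we used Lemma~\ref{lem:local}. Together with \eqref{eq:theta}, this proves the asserted comparison and Proposition~\ref{prop:orbifold}.\qed

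\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Suppose no subsequence converges smoothly. Proposition~\ref{prop:orbifold} holds for every small $\delta$. A diagonal choice gives $\delta_j\to0$ and pieces of chains with nontrivial group, whose lengths tend to infinity and whose scales tend to zero.

Rescale at the middle of these pieces. The metrics $\tilde g_j$ converge to a flat model consisting of a doubly infinite chain. As noted in the proof of Lemma~\ref{lem:count}, this is a cone $C_\Gamma$ with the same order $|\Gamma|>1$. By \eqref{eq:exp} with $s=0$, the metrics $g_j$ and their inverses have the same limit in $L^p_{\rm loc}$. The energy of $g_j$ on each Whitney ball is at most $\delta_j^7\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conformal}]
Suppose the second alternative of Theorem~\ref{thm:main}(iii) occurs, and let $\eta>0$. Truncate the radial Sobolev extremal near the origin and near infinity. This gives a function $u$ with compact support in $C_\Gamma$ and
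\[
 6\|\nabla u\|_2^2\le\bigl(Y(S^4)|\Gamma|^{-1/2}+\eta\bigr)\|u\|_4^2.
\]
Transplant $u$ by $F_j$. The metrics converge in $L^p$, and the scalar curvature tends to zero in $L^2$ on the support. So for large $j$ the Yamabe quotient of $u$ is at most $Y(S^4)/\sqrt2+2\eta$. This proves the second assertion.

For the first, let all $g_j$ be conformal to a fixed metric $\bar g$. Dilating $u$ gives arbitrarily many such test functions with disjoint supports. One of them has support of arbitrarily small $\bar g$-volume. By conformal invariance we get a function $f$ on $(M,\bar g)$ with the same support and the same Yamabe quotient.

Aubin's inequality \cite{Aub} states that
\[
 (Y(S^4)-\eta)\|f\|_4^2\le6\|\nabla f\|_2^2+C(\eta,\bar g)\|f\|_2^2.
\]
Since $\|f\|_2^2\le\Vol_{\bar g}(\operatorname{supp}f)^{1/2}\|f\|_4^2$, the Yamabe quotient of $f$ is at least $Y(S^4)-2\eta$. For small $\eta$ this is a contradiction.
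\end{proof}

\end{document}
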